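\documentclass[12pt,a4paper,leqno]{amsart}

\usepackage{amsmath,amsfonts,amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Rn}{{\mathbb{R}^n}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\uloc}{\mathrm{uloc}}
\newcommand{\nm}[2]{\|#1\,|\,#2\|}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
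\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Singular steady flows in Besov-Morrey spaces]{Singular steady flows and uniqueness for the Navier-Stokes equations in critical Besov-Morrey spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
In this paper we decide in which of the scaling critical Besov-Morrey spaces $\cN^{n/u-1}_{p,u,q}$, with $n\ge3$, $1\le p\le u\le\infty$ and $0<q<\infty$, the finite energy mild solutions of the Navier-Stokes equations are unconditionally unique. This happens if and only if $q\le1$ or $2u<np$. In all other cases, and also in the closure of the test functions in the limiting Morrey space $M_{2,n}$, the zero datum has infinitely many solutions of arbitrarily small norm. The main tool is a family of nonzero stationary solutions of the unforced equations which have finite energy, have arbitrarily small critical norm, and are smooth outside an explicit Cantor set of dimension $n-2$.
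\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The Besov-Morrey spaces $\cN^s_{p,u,q}$ arise when the dyadic blocks of a distribution are measured in a Morrey space $M_{p,u}$ instead of $L_p$. Kozono and Yamazaki \cite{KY94} designed them in order to solve the Navier-Stokes equations
\begin{equation}\label{NS}
\partial_t v-\Delta v+\dv(v\otimes v)+\nabla\pi=0,\qquad \dv v=0,\qquad v(0)=v_0,
\end{equation}
on $\Rn$ for rough data. Their work came after that of Kato \cite{Kato92} and Taylor \cite{Tay92} in Morrey spaces, and was continued by Mazzucato \cite{Maz03}. The scale has since been studied for its own sake. Almeida and Caetano \cite{AC} extended it to indices which all vary from point to point, and they name \eqref{NS} as a possible field of application. Here we return to that application, with constant exponents, and ask which spaces of the scale single out a solution.

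The spaces compatible with the scaling of \eqref{NS} are $M_{p,n}$ and $\cN^{n/u-1}_{p,u,q}$. The existence theorems of \cite{Kato92,KT01,KY94,Tay92} give solutions which are unique among those obeying auxiliary bounds for $t>0$. Uniqueness in a space $X$ is called \emph{unconditional} if it holds in all of $C([0,T],X)$. For $X=L_n$, $n\ge3$, this was proved by Furioli, Lemari\'e-Rieusset and Terraneo \cite{FLT00} and by Lions and Masmoudi \cite{LM01}. It also holds in the closure $\mathring M_{p,n}$ of the test functions in $M_{p,n}$ when $p>2$, see \cite{FLT00,LR07}; related spaces are treated in \cite{FPV22}. The proofs break down at $p=2$, the smallest exponent for which $v\otimes v$ is locally integrable. As far as we know, this limiting case has remained open.

In the opposite direction, convex integration has produced non-unique finite energy solutions \cite{BV19} and nontrivial stationary ones (\cite{Luo19} for $n\ge4$; see also the preprint \cite{CL19} for $n=3$), but in supercritical spaces. At critical regularity, the non-unique smooth solutions of \cite{CP25,CLY26} start from specially built rough data. Recently Fujii \cite{Fuj26} settled unconditional uniqueness in the critical Besov spaces, and Cheskidov and Hou \cite{CH26} disproved it in all Besov spaces of negative smoothness. Both constructions leave the class of locally square integrable fields, and $v\otimes v$ is defined only as a distribution. Cheskidov and Hou also showed that periodic stationary solutions in $L_2\cap B^{-1}_{\infty,1}$ are trivial.

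In this paper we give the complete answer for square integrable solutions. Let $n\ge3$, $1\le p\le u\le\infty$ and $0<q<\infty$. We prove (Theorem~\ref{thm:main}) that
\[
\text{uniqueness holds in }C\big([0,T],L_2\cap\cN^{n/u-1}_{p,u,q}\big)
\quad\Longleftrightarrow\quad q\le1\ \text{ or }\ 2u<np,
\]
and that it fails in $C([0,T],L_2\cap\mathring M_{2,n})$. Whenever it fails, it does so for every Schwartz datum, including $v_0=0$. The Morrey index is essential here, since $2u<np$ is automatic when $p=u<\infty$.

The negative part rests on stationary flows of a new kind, which are our principal result (Theorem~\ref{thm:steady}). Let $\Sigma$ be the corner Cantor set of dimension $n-2$ in $\Rn$. For $n=3$ it is obtained by repeatedly replacing a cube by its eight corner cubes of relative size $1/8$, and it has finite length. For every large $\lambda$ we find a nonzero $V\in L_2$ which solves the unforced stationary equations in all of $\Rn$, is smooth exactly outside $\Sigma$, and satisfies
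\[
|V(x)|\le\frac{c}{d(x)\,\big(\lambda+\log_+(1/d(x))\big)},\qquad d(x)=\dist(x,\Sigma).
\]
Its norm in $\mathring M_{2,n}$, and in $\cN^1_{1,n/2,q}$ for each $q>1$, tends to zero as $\lambda\to\infty$.

We do not use convex integration. A small constant stress $\sigma$ spread over $\Sigma$ drives a Stokes flow. In codimension two, the Reynolds stress of this flow contributes on average the same amount $\Gamma(\sigma,\sigma)$ at every scale, where $\Gamma$ is bilinear. A solution must therefore satisfy, approximately, $\sigma_k=\sigma_{k+1}+\Gamma(\sigma_k,\sigma_k)$, where $\sigma_k$ is the stress stored below the $k$-th scale. We show that $\Gamma(\sigma_*,\sigma_*)=\sigma_*$ for some $\sigma_*\ne0$. Then $\sigma_k=\sigma_*/(\lambda+k)$ tends to zero, so that no force remains on $\Sigma$. To turn this into an exact solution we use a law of large numbers on $\Sigma$, which reduces the linearized equations to a matrix recursion.

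The logarithmic profile has a scalar precedent in the singular solutions of $-\Delta f=f^{n/(n-2)}$, which cause non-uniqueness for the corresponding heat equation \cite{NS85,Ter02}. The plan of correcting an approximate singular solution through a right inverse in weighted spaces is that of Pacard \cite{Pac93} and Mazzeo and Pacard \cite{MP96}.

The paper has two parts, which follow the preliminaries in Section~\ref{sec:prelim}. In the first we estimate Stokes potentials near $\Sigma$ (Section~\ref{sec:potentials}), prove the averaging formula on which the construction depends (Section~\ref{sec:averaging}), and obtain the stationary solutions (Section~\ref{sec:steady}). The second deals with the initial value problem: non-uniqueness in Section~\ref{sec:nonunique}, and uniqueness and the final classification in Section~\ref{sec:unique}. Three auxiliary lemmas are proved in the Appendix.

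\section{Preliminaries}\label{sec:prelim}

We always assume $n\ge3$. We write $f\lesssim g$ or $f=O(g)$ when $|f|\le cg$, and $f\approx g$ for a two-sided estimate. The constants may depend on $n$ and on fixed exponents, but never on the parameter $\lambda$ or on indices of scales. The norm in $L_\infty$ is abbreviated to $\|\cdot\|_\infty$. By $\Sym$ we mean the real symmetric $n\times n$ matrices, and $a\odot b:=\frac12(a\otimes b+b\otimes a)$. The space $L_{m,\uloc}$ is normed by $[f]_m:=\sup_x\nm{f}{L_m(B(x,1))}$.

\subsection{Morrey and Besov-Morrey spaces}

For $1\le p\le u\le\infty$ put
\[
\nm{f}{M_{p,u}}:=\sup_{x\in\Rn,\,r>0}r^{\frac nu-\frac np}\nm{f}{L_p(B(x,r))}.
\]
The closure $\mathring M_{p,n}$ of $C_c^\infty$ in $M_{p,n}$ contains $L_n$. Fix a real radial $\varphi\in C_c^\infty(B(0,2))$ equal to $1$ on $B(0,1)$. Let $P_jf:=(\varphi(2^{-j}\cdot)\hat f)^\vee$, $\Delta_0:=P_0$, and $\Delta_j:=P_j-P_{j-1}$ for $j\ge1$. Then
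\[
\nm{f}{\cN^s_{p,u,q}}:=\big\|\big(2^{js}\nm{\Delta_jf}{M_{p,u}}\big)_{j\ge0}\,\big|\,\ell_q\big\|,
\]
and $\cN^s_{p,\infty,q}=B^s_{\infty,q}$. H\"older's inequality and the bound $\|\Delta_jf\|_\infty\lesssim2^{jn/u}\nm{\Delta_jf}{M_{p,u}}$ give
\begin{equation}\label{embed}
\cN^{n/u-1}_{p,u,q}\hookrightarrow\cN^{n/u_1-1}_{p_1,u_1,q}\hookrightarrow B^{-1}_{\infty,q}\qquad\text{if}\quad u\le u_1<\infty,\quad \frac{p_1}{u_1}\le\frac pu .
\end{equation}
We denote by $\cN_{p,u,q}$ the closure of the bounded elements in $\cN^{n/u-1}_{p,u,q}$. For $q<\infty$ it is the whole space.

The following variant of $\cN^s_{1,n/2,q}$ also controls the energy. Let $E:=M_{1,n/2}\cap L_1$ and
\[
a_0(f):=\nm{\Delta_0f}{M_{1,n/2}\cap L_2},\qquad a_j(f):=\nm{\Delta_jf}{E}\quad(j\ge1).
\]
The space $\cZ^s_q$ is normed by $\nm{(2^{js}a_j(f))_j}{\ell_q}$. Thus $\cZ^s_q\hookrightarrow\cN^s_{1,n/2,q}$ and $\|\Delta_jf\|_\infty\lesssim4^ja_j(f)$.

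\begin{lemma}\label{lem:product}
\emph{(i)} $\cZ^1_2\hookrightarrow L_2\cap\mathring M_{2,n}$.

\emph{(ii)} If $\alpha,\beta\in[0,1)$, $\alpha+\beta>0$ and $f,g\in L_2$, then
\[
\nm{\Delta_j(fg)}{E}\lesssim2^{-j(\alpha+\beta)}\nm{f}{\cZ^{1+\alpha}_\infty}\,\nm{g}{\cZ^{1+\beta}_\infty}.
\]
\end{lemma}

\begin{proof}
We use the identity
\begin{equation}\label{telescope}
P_Jf\,P_Jg=\Delta_0f\,\Delta_0g+\sum_{k=1}^J\big(P_{k-1}f\,\Delta_kg+\Delta_kf\,P_kg\big),
\end{equation}
whose first term has $E$-norm $\lesssim a_0(f)a_0(g)$. For $g=\bar f$ it gives
\[
\nm{|P_Jf|^2}{E}\lesssim\sum_k\sum_{i\le k}2^{i-k}\,2^ia_i(f)\,2^ka_k(f)\lesssim\nm{f}{\cZ^1_2}^2 .
\]
Since $P_Jf\in L_2\cap L_\infty\subset L_n$ and $P_Jf\to f$ in $\cZ^1_2$, we get (i).

In (ii) normalize $f$ and $g$. Then $\|P_kf\|_\infty\lesssim2^{k(1-\alpha)}$ and $\|P_kg\|_\infty\lesssim2^{k(1-\beta)}$, so the $k$-th term of \eqref{telescope} has $E$-norm $\lesssim2^{-k(\alpha+\beta)}$. It is annihilated by $\Delta_j$ if $k<j-3$. Let $J\to\infty$.
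\end{proof}

\subsection{Mild and stationary solutions}

Let $\mathbb P$ be the Leray projection and $K_s$ the kernel of $e^{s\Delta}\mathbb P\dv$. We use the standard bounds $|D^\alpha K_s(x)|\lesssim(\sqrt s+|x|)^{-n-1-|\alpha|}$. In particular $\nm{K_s}{L_1}\lesssim s^{-1/2}$. If $Z$ is a Lebesgue, Morrey or uniformly local Lebesgue space, then
\begin{equation}\label{heat}
\nm{\Delta_je^{s\Delta}f}{Z}+\sqrt s\,\nm{\Delta_j(K_s*f)}{Z}\lesssim(1+4^js)^{-1}\nm{\Delta_jf}{Z},\qquad0<s\le1.
\end{equation}
Put $SF(t):=\int_0^tK_s*F(t-s)\,ds$. A \emph{mild solution} with divergence free datum $v_0\in L_{2,\uloc}$ is a real vector field $v$, bounded on $[0,T]$ with values in $L_{2,\uloc}$, such that
\[
v(t)=e^{t\Delta}v_0-S(v\otimes v)(t),\qquad0\le t\le T.
\]
It solves \eqref{NS} in the sense of distributions.

Koch and Tataru \cite{KT01} proved that $(f,g)\mapsto S(f\otimes g)$ is bounded, uniformly in $T$, on the space normed by
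\[
\nm{f}{\cK_T}:=\sup_{0<t\le T}\sqrt t\,\|f(t)\|_\infty+\sup_{x,\ r^2\le T}\Big(r^{-n}\int_0^{r^2}\!\!\int_{B(x,r)}|f|^2\Big)^{1/2}.
\]
We need the following well-known consequence, whose proof is recalled in the Appendix.

\begin{lemma}\label{lem:regular}
Let $v_0\in L_{2,\uloc}$ be divergence free, with $\nm{e^{t\Delta}v_0}{\cK_T}\to0$ as $T\to0$. Then on some interval $[0,T]$ there is a mild solution $z$ with datum $v_0$ such that $\sqrt t\,\|z(t)\|_\infty$ is bounded and tends to $0$ as $t\to0$.
\end{lemma}

On $\Sym$-valued functions, $\Delta^{-1}\mathbb P\dv$ is the convolution with the kernel
\begin{equation}\label{K}
K(x)\sigma=\frac1{2|S^{n-1}|}\Big(n\,\frac{x\cdot\sigma x}{|x|^2}-\tr\sigma\Big)\frac x{|x|^n},
\end{equation}
whose symbol is $\sigma\mapsto-i|\xi|^{-2}(\Id-|\xi|^{-2}\xi\otimes\xi)\sigma\xi$. Suppose that $V\in L_2$ satisfies
\begin{equation}\label{steady}
V=K*(V\otimes V).
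\end{equation}
Then $\dv V=0$ and $-\Delta V+\dv(V\otimes V)+\nabla\pi=0$ in $\mathcal S'(\Rn)$ for some $\pi$. Moreover $v(t)\equiv V$ is a mild solution, because $V-e^{t\Delta}V=-\int_0^te^{s\Delta}\Delta V\,ds$.

\subsection{A Cantor set of codimension two}

Let $\theta:=2^{-n/(n-2)}<\frac12$, $\ell_k:=\theta^k$ and $Q_0:=[-\frac12,\frac12]^n$. The \emph{children} of a cube of side $\ell_k$ are the $2^n$ cubes of side $\ell_{k+1}$ in its corners. Let $\cD_k$ be the $k$-th generation of descendants of $Q_0$, and let $c_Q$ be the centre of $Q$. The set $\Sigma:=\bigcap_k\bigcup_{Q\in\cD_k}Q$ carries the probability measure $\mu$ given by
\[
\mu(Q)=2^{-nk}=\ell_k^{n-2},\qquad Q\in\cD_k.
\]
We write $\E_k$ for the operator which takes $\mu$-averages over the cubes of $\cD_k$, and $Q_k(z)$ for the cube of $\cD_k$ containing $z\in\Sigma$. Put
\[
d(x):=\dist(x,\Sigma),\qquad\omega(x):=\min\{d(x)^{-1},d(x)^{1-n}\}.
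\]

Let $Q^*$ be the concentric dilate of $Q$ by the factor $2-2\theta$. Distinct cubes of $\cD_k$ are at distance at least $(1-2\theta)\ell_{k-1}$. Hence the cubes $Q^*$, $Q\in\cD_k$, are at mutual distance $\gtrsim\ell_k$. If $R$ is a child of $Q\in\cD_k$, then $R^*$ lies in $Q^*$, at distance $\gtrsim\ell_k$ from its boundary. We use these two separation properties without further comment. Define
\[
A_Q:=Q^*\setminus\bigcup_{R\text{ child of }Q}R^*,\qquad A_k:=\bigcup_{Q\in\cD_k}A_Q\quad(k\ge0),\qquad A_{-1}:=\Rn\setminus Q_0^*.
\]
The sets $A_k$ partition $\Rn\setminus\Sigma$. For $k\ge0$ we have $d\approx\ell_k$ on $A_k$ and $|A_k|\approx\ell_k^2$. Let $\phi_k:=\chi_{A_k}/|A_k|$ for $k\ge0$, and $\phi_{-1}:=\omega^2\chi_{A_{-1}}$. Then $\phi_k\approx\omega^2\chi_{A_k}$ for all $k$, and
\begin{equation}\label{mass}
\int_{Q^*}\phi_j=\mu(Q)\qquad\text{for } Q\in\cD_k,\ j\ge k.
\end{equation}

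\begin{lemma}
Let $If(x):=\int|x-y|^{1-n}f(y)\,dy$. For $j\ge-1$, $x\notin\Sigma$ and $r>0$,
\begin{gather}
\nm{\phi_j}{E}\lesssim1,\qquad\int_{|x-y|\ge r}|x-y|^{1-n}\phi_j(y)\,dy\lesssim r^{-1},\label{tail}\\
I\phi_j(x)\lesssim\min\{\ell_j^{-1},\omega(x)\}.\label{Iphi}
\end{gather}
\end{lemma}

\begin{proof}
Let $j\ge0$. A ball of radius $\ell_k$ meets boundedly many $Q^*$ with $Q\in\cD_k$. By \eqref{mass} and $\phi_j\lesssim\ell_j^{-2}$, the integral of $\phi_j$ over any ball of radius $r$ is $\lesssim\min\{1,r^{n-2},\ell_j^{-2}r^n\}$. Summing over dyadic annuli gives \eqref{tail} and $I\phi_j\lesssim\ell_j^{-1}$. This proves \eqref{Iphi} unless $d(x)$ exceeds a large multiple of $\ell_j$. In that case $\dist(x,A_j)\ge d(x)/2$, and we use \eqref{tail} and $\int\phi_j=1$.

For $j=-1$ we have $\phi_{-1}\lesssim(1+|y|)^{2-2n}$ with $2n-2>n$. This gives \eqref{tail} and $I\phi_{-1}\lesssim(1+|x|)^{1-n}$.
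\end{proof}

\section{Stokes potentials near the Cantor set}\label{sec:potentials}

\subsection{Weighted spaces}

Let $\lambda\ge2$. Put $\lambda_k:=\lambda+k$, and $\Lambda(x):=\lambda_k$ for $x\in A_k$. Thus $\Lambda\approx\lambda+\log_+(1/d)$ and $\lambda_j/\lambda_k\le1+|j-k|$.

\begin{definition}
For $\gamma\ge1$, the space $X_\gamma$ of vector fields and the space $Y_\gamma$ of $\Sym$-valued functions are normed by
\[
\nm{f}{X_\gamma}:=\|\Lambda^\gamma\omega^{-1}f\|_\infty,\qquad\nm{F}{Y_\gamma}:=\|\Lambda^{1+\gamma}\omega^{-2}F\|_\infty.
\]
The \emph{mean stress} $\tau_k(F)$, $k\ge0$, is the function on $\Sigma$ which equals $\mu(Q)^{-1}\int_{Q^*}F$ on each $Q\in\cD_k$.
\end{definition}

Clearly
\begin{equation}\label{algebra}
\nm{f\odot g}{Y_\gamma}\le\nm{f}{X_1}\,\nm{g}{X_\gamma},\qquad\nm{f}{X_\gamma}\lesssim\lambda^{\gamma-\beta}\nm{f}{X_\beta}\quad(\beta\ge\gamma).
\end{equation}
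If $\nm{F}{Y_\gamma}\le1$ and $Q\in\cD_k$, then
\begin{equation}\label{Fbounds}
|F|\lesssim\sum_{j\ge-1}\lambda_j^{-1-\gamma}\phi_j,\qquad\int_{A_Q}|F|\lesssim\lambda_k^{-1-\gamma}\mu(Q),\qquad\int_{Q^*}|F|\lesssim\lambda_k^{-\gamma}\mu(Q).
\end{equation}
In particular $Y_\gamma\subset L_1$ and $X_1\subset L_2$. The second part of the next lemma says that, to leading order, $K*F$ depends only on the mean stresses of $F$.

\begin{lemma}\label{lem:potential}
Let $\gamma\ge1$ and $F\in Y_\gamma$.

\emph{(i)} $|K*F|\lesssim I|F|\lesssim\Lambda^{-\gamma}\omega\,\nm{F}{Y_\gamma}$.

\emph{(ii)} $\nm{K*F}{X_{\gamma+1/2}}\lesssim\nm{F}{Y_\gamma}+\sup_k\lambda_k^{\gamma+1/2}\|\tau_k(F)\|_\infty$.
\end{lemma}

\begin{proof}
Let $\nm{F}{Y_\gamma}\le1$ and $x\in A_k$, $k\ge-1$. By \eqref{Iphi} and \eqref{Fbounds}, the sets $A_j$ with $j\le k+1$ contribute to $I|F|(x)$ at most a constant times
\begin{equation}\label{coarse}
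\omega(x)\sum_{j\le k+1}\lambda_j^{-1-\gamma}\theta^{k-j}\lesssim\lambda_k^{-1-\gamma}\omega(x).
\end{equation}
The others contribute $\lesssim\omega(x)\sum_{j\ge k+2}\lambda_j^{-1-\gamma}\lesssim\lambda_k^{-\gamma}\omega(x)$. This proves (i).

For (ii) let $\beta:=\gamma+\frac12$ and assume also that $|\tau_j(F)|\le\lambda_j^{-\beta}$ for all $j$. By \eqref{coarse}, it remains to consider the cubes $Q^*$ with $Q\in\cD_{k+2}$. Fix one of them and put $D:=|x-c_Q|$. Then $|x-y|\approx D\gtrsim\ell_k$ for $y\in Q^*$. If $R$ is $Q$ or one of its descendants, let
\[
m_R:=\int_{R^*}F,\qquad J_R:=\int_{R^*}\big(K(x-y)-K(x-c_R)\big)F(y)\,dy.
\]
With $R'$ running over the children of $R\in\cD_j$, we have
\begin{align*}
J_R-\sum_{R'}J_{R'}={}&\int_{A_R}\big(K(x-y)-K(x-c_R)\big)F(y)\,dy\\
&+\sum_{R'}\big(K(x-c_{R'})-K(x-c_R)\big)m_{R'}.
\end{align*}
By the mean value theorem this is $O(\ell_jD^{-n}\lambda_j^{-\beta}\mu(R))$. The sum of the $|J_R|$ over one generation tends to zero as $j\to\infty$, so summation gives $|J_Q|\lesssim\ell_kD^{-n}\lambda_k^{-\beta}\mu(Q)$. Adding $K(x-c_Q)m_Q$, we obtain
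\[
\Big|\int_{Q^*}K(x-y)F(y)\,dy\Big|\lesssim\lambda_k^{-\beta}D^{1-n}\mu(Q)\approx\lambda_k^{-\beta}\int_{Q^*}|x-y|^{1-n}\phi_{k+2}(y)\,dy.
\]
Now sum over $Q$ and apply \eqref{Iphi}.
\end{proof}

\subsection{The quadratic interaction}

For $z\ne0$ and $\sigma,\sigma'\in\Sym$ put
\[
G(z)(\sigma,\sigma'):=\int_{\Rn}K(x)\sigma\odot K(x+z)\sigma'\,dx .
\]
The integral converges absolutely because $n\ge3$. The kernel $G$ is smooth away from the origin and homogeneous of degree $2-n$. Since $K$ is odd, $G$ is even in $z$ and symmetric in $(\sigma,\sigma')$. By Lemma~\ref{lem:potential}(i) and Fubini's theorem,
\begin{equation}\label{energy}
\int(K*F)\odot(K*F')=\iint G(y-y')\big(F(y),F'(y')\big)\,dy\,dy',\qquad F,F'\in Y_1.
\end{equation}
We define the symmetric bilinear map $\Gamma:\Sym\times\Sym\to\Sym$ by
\[
\Gamma(\sigma,\sigma'):=\iint_{Q_1(y)\ne Q_1(y')}G(y-y')(\sigma,\sigma')\,d\mu(y)\,d\mu(y').
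\]

\begin{proposition}\label{pro:idempotent}
There is $\sigma_*\in\Sym$, $\sigma_*\ne0$, with $\Gamma(\sigma_*,\sigma_*)=\sigma_*$.
\end{proposition}

\begin{proof}
\underline{Step 1}: Let $\sigma:=e_1\otimes e_1$. The measure $\mu$ is invariant under the symmetries of the cube, and $K$ is equivariant under them by \eqref{K}. The coordinate reflections and the permutations of $x_2,\dots,x_n$ fix $\sigma$. Hence
\[
\Gamma(\sigma,\sigma)=\kappa\sigma+\kappa'\Id
\]
for some real $\kappa,\kappa'$. Also $\Gamma(\Id,\cdot)=0$, because $K\,\Id=0$. If $\kappa\ne0$, then $\sigma_*:=\kappa^{-2}(\kappa\sigma+\kappa'\Id)$ has the required property. We suppose that $\kappa=0$ and derive a contradiction.

\underline{Step 2}: Let $f:=K*(\sigma\phi_k)$. We compute $\int f\otimes f$ from \eqref{energy}. The pairs $(y,y')$ lying in the same $A_Q$, $Q\in\cD_k$, contribute $O\big(\sum_Q\mu(Q)^2\ell_k^{2-n}\big)=O(1)$. Every other pair lies in $R^*\times R'^*$, where $R\ne R'$ are children of some $Q\in\cD_j$ with $j<k$. For a given $Q$, replacing $\phi_k$ by $\mu$ causes an error $O(\ell_k\ell_j^{1-n}\mu(Q)^2)=O(\theta^{k-j}\mu(Q))$, by \eqref{mass}. After the replacement the contribution of $Q$ is $\mu(Q)\Gamma(\sigma,\sigma)$, by homogeneity. Therefore $\int f\otimes f=k\,\Gamma(\sigma,\sigma)+O(1)$, and
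\[
\mathcal E_k:=\int\Big((n-1)f_1^2-\sum_{i\ge2}f_i^2\Big)=(n-1)k\kappa+O(1)=O(1).
\]

\underline{Step 3}: Write $s_i:=\xi_i^2/|\xi|^2$. From the symbol of $K$,
\[
|\hat f_1|^2=s_1(1-s_1)^2\,\frac{|\hat\phi_k|^2}{|\xi|^2},\qquad\sum_{i\ge2}|\hat f_i|^2=s_1^2(1-s_1)\,\frac{|\hat\phi_k|^2}{|\xi|^2}.
\]
The function $|\hat\phi_k|$ is invariant under all permutations of the coordinates. By Plancherel's theorem, $n\mathcal E_k=\int h\,|\xi|^{-2}|\hat\phi_k|^2\,d\xi$, where
\[
h=\sum_is_i(1-s_i)(n-1-ns_i)=\sum_{i<j}s_is_j\big(2n-2-n(s_i+s_j)\big)\ge(n-2)s_1s_2.
\]
Since $\hat\phi_k\to\hat\mu$ pointwise, Fatou's lemma yields $\xi_1\xi_2|\xi|^{-3}\hat\mu\in L_2$.

\underline{Step 4}: Take a smooth $\psi$, supported in the interior of $Q_0^*$ and equal to $x_1x_2$ near $Q_0$. Put $\Psi_k(x):=\sum_{Q\in\cD_k}\ell_k^2\,\psi((x-c_Q)/\ell_k)$. Then $\partial_1\partial_2\Psi_k=1$ on $\Sigma$, $\Psi_k\to0$ in $L_1$, and $\int|\nabla^3\Psi_k|^2\approx2^{nk}\ell_k^{n-2}=1$. Hence $|\xi|^3\hat\Psi_k\to0$ weakly in $L_2$. By Step 3,
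\[
1=\int\partial_1\partial_2\Psi_k\,d\mu=-\int|\xi|^3\hat\Psi_k\;\overline{\xi_1\xi_2|\xi|^{-3}\hat\mu}\;d\xi\longrightarrow0,
\]
which is absurd.
\end{proof}

\section{An averaging formula}\label{sec:averaging}

Fix $\sigma_*$ as in Proposition~\ref{pro:idempotent}. Our approximate solution is
\[
W:=K*F_0,\qquad F_0:=\sigma_*\sum_{j\ge0}\frac{\phi_j}{\lambda_j\lambda_{j+1}}.
\]
We have $\nm{F_0}{Y_1}\lesssim1$, and hence $\nm{W}{X_1}\lesssim1$. By \eqref{mass}, $\tau_k(F_0)=\sigma_*/\lambda_k$. The next theorem computes the mean stress created by the interaction of $W$ with an arbitrary Stokes potential.

\begin{theorem}\label{thm:average}
Let $\gamma\ge1$ and $F\in Y_\gamma$. For every $k\ge0$, uniformly on $\Sigma$,
\begin{equation}\label{average}
\Big|\tau_k\big(W\odot(K*F)\big)-\sum_{j\ge k}\frac1{\lambda_j}\,\Gamma\big(\sigma_*,\E_k\tau_{j+1}(F)\big)\Big|\lesssim\lambda_k^{-\gamma-1/2}\,\nm{F}{Y_\gamma}.
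\end{equation}
\end{theorem}

\begin{proof}
Let $\nm{F}{Y_\gamma}\le1$ and fix $Q\in\cD_k$.

\underline{Step 1}: We localize to $Q^*$. Write $F^{\rm in}:=F\chi_{Q^*}$ and $F^{\rm out}:=F-F^{\rm in}$. Then
\begin{align*}
|K*F^{\rm out}(x)|&\lesssim\lambda_k^{-\gamma}\ell_k^{-1}&&(x\in Q^*),\\
|K*F^{\rm in}(x)|&\lesssim\lambda_k^{-\gamma}\mu(Q)\,|x-c_Q|^{1-n}&&(x\notin Q^*).
\end{align*}
For the first bound use \eqref{Iphi} on $A_j$ when $j\le k$. When $j>k$ use \eqref{tail}, since $A_j\setminus Q^*$ is at distance $\gtrsim\ell_k$ from $Q^*$. For the second bound use $|F|\lesssim\lambda_k^{-1-\gamma}\ell_k^{-2}$ on $A_Q$, and use \eqref{Fbounds} on $Q^*\setminus A_Q$, where $|x-y|\approx|x-c_Q|$. Furthermore, Lemma~\ref{lem:potential}(i) and \eqref{mass} give
\[
\int_{Q^*}I|F|\lesssim\lambda_k^{-\gamma}\sum_{j\ge k}\ell_j\,\mu(Q)\lesssim\lambda_k^{-\gamma}\ell_k\,\mu(Q).
\]

These three estimates also hold for $F_0$, with $\gamma=1$. In $\int_{Q^*}(K*F_0)\odot(K*F)$ we may therefore replace $F_0,F$ by $F_0^{\rm in},F^{\rm in}$, and then extend the integral to $\Rn$. Each operation costs $O(\lambda_k^{-1-\gamma}\mu(Q))$. By \eqref{energy},
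\begin{equation}\label{localized}
\int_{Q^*}W\odot(K*F)=\int_{Q^*}\Phi(y)F(y)\,dy+O\big(\lambda_k^{-1-\gamma}\mu(Q)\big),
\end{equation}
where $\Phi(y)$ is the linear map $\int_{Q^*}G(y-y')(F_0(y'),\cdot)\,dy'$ on $\Sym$.

\underline{Step 2}: For $z\in\Sigma$ and $j\ge0$ define
\[
H_j(z):=\int_{Q_j(z)\setminus Q_{j+1}(z)}G(z-y')(\sigma_*,\cdot)\,d\mu(y').
\]
These maps are uniformly bounded. We claim that, for $z\in Q\cap\Sigma$, $m\ge k$ and $y\in A_{Q_m(z)}$,
\begin{equation}\label{Phi}
\Phi(y)=\sum_{j=k}^{m-1}\frac{H_j(z)}{\lambda_j}+O(\lambda_k^{-1}).
\end{equation}

Write $Q_j=Q_j(z)$. The cube $Q^*$ is the disjoint union of $Q_m^*$, of the sets $A_{Q_j}$ with $k\le j<m$, and of the cubes $R^*$, where $R\ne Q_{j+1}$ is a child of $Q_j$ and $k\le j<m$.

Any set $A_R$ with $R\in\cD_j$ contributes $O(\lambda_j^{-2})$ to $\Phi(y)$, because $\int_{A_R}|y-y'|^{2-n}\,dy'\lesssim\ell_j^2$. We apply this to $Q_k,\dots,Q_m$ and to the children of $Q_m$, which gives $O(\lambda_k^{-1})$ in total. The rest of $Q_m^*$ is at distance $\gtrsim\ell_m$ from $y$, and contributes $O(\lambda_m^{-1})$ by \eqref{Fbounds}.

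Now let $R\ne Q_{j+1}$ be a child of $Q_j$. Both $y$ and $z$ lie in $Q_{j+1}^*$, with $|y-z|\lesssim\ell_m$, and $|\nabla G|\lesssim\ell_j^{1-n}$ on the convex set $Q_{j+1}^*-R^*$. By \eqref{mass}, for $i>j$,
\[
\int_{R^*}G(y-y')\phi_i(y')\,dy'=\int_RG(z-y')\,d\mu(y')+O\big(\theta^{i-j}+\theta^{m-j}\big).
\]
Insert $\sigma_*$, divide by $\lambda_i\lambda_{i+1}$, and sum over $i>j$ and over $R$. The result is
\[
\frac{H_j(z)}{\lambda_{j+1}}+O\big(\lambda_j^{-2}+\lambda_j^{-1}\theta^{m-j}\big).
\]
Within the same error we may replace $\lambda_{j+1}$ by $\lambda_j$. Summation over $j$ proves \eqref{Phi}.

\underline{Step 3}: We replace $H_j$ by its mean. Let $T_j$ be the homothety of $Q_j(z)$ onto $Q_0$. Since $G$ has degree $2-n$ and $\mu(Q_j(z))=\ell_j^{n-2}$, we have $H_j(z)=H_0(T_jz)$. Consequently
\[
\E_jH_j=\int H_0\,d\mu=\Gamma(\sigma_*,\cdot)=:\bar H.
\]
The function $H_0$ is Lipschitz on each cube of $\cD_1$, so $|H_i-\E_jH_i|\lesssim\theta^{j-i}$ for $i<j$. Hence, for $k\le i<j$,
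\[
\E_k\langle H_i-\bar H,H_j-\bar H\rangle=\E_k\langle H_i-\E_jH_i,H_j-\bar H\rangle=O(\theta^{j-i}).
\]
Put $D_m:=\sum_{j=k}^{m-1}\lambda_j^{-1}(H_j-\bar H)$. It follows that, uniformly in $m$,
\begin{equation}\label{LLN}
\E_k|D_m|^2\lesssim\sum_{j\ge k}\lambda_j^{-2}\lesssim\lambda_k^{-1}.
\end{equation}

\underline{Step 4}: Let $b_m:=\sum_{j=k}^{m-1}\lambda_j^{-1}$. If $R\in\cD_m$ and $R\subset Q$, then \eqref{Phi} shows that $\sup_{A_R}|\Phi-b_m\bar H|\lesssim|D_m(z)|+\lambda_k^{-1}$ for every $z\in R\cap\Sigma$. By \eqref{Fbounds} and \eqref{LLN},
\[
\int_{Q^*\cap A_m}|\Phi-b_m\bar H|\,|F|\lesssim\lambda_m^{-1-\gamma}\int_Q\big(|D_m|+\lambda_k^{-1}\big)\,d\mu\lesssim\lambda_m^{-1-\gamma}\lambda_k^{-1/2}\mu(Q).
\]
These errors add up, over $m\ge k$, to $O(\lambda_k^{-\gamma-1/2}\mu(Q))$. Finally, by absolute convergence,
\[
\sum_{m\ge k}b_m\int_{Q^*\cap A_m}F=\sum_{j\ge k}\frac1{\lambda_j}\sum_{m>j}\int_{Q^*\cap A_m}F=\sum_{j\ge k}\frac1{\lambda_j}\int_Q\tau_{j+1}(F)\,d\mu .
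\]
Together with \eqref{localized}, this proves \eqref{average}.
\end{proof}

Let $\sL:=2\Gamma(\sigma_*,\cdot)$, a linear map on $\Sym$. From now on we fix $\gamma\in(1,\frac32)$ which is not the real part of an eigenvalue of $\sL$. The main term of \eqref{average} leads to a linear problem which can be solved explicitly. The proof is given in the Appendix.

\begin{lemma}\label{lem:model}
For large $\lambda$ there is a linear map $F\mapsto F'$ on $Y_\gamma$, with norm bounded independently of $\lambda$, such that
\[
\tau_k(F')-\sum_{j\ge k}\frac1{\lambda_j}\,\sL\,\E_k\tau_{j+1}(F')=\tau_k(F),\qquad k\ge0.
\]
\end{lemma}

\begin{corollary}\label{cor:inverse}
For large $\lambda$ the operator $\mathcal Aw:=w-2K*(W\odot w)$ has a right inverse $\mathcal R$ on $X_\gamma$, with norm bounded independently of $\lambda$.
\end{corollary}

\begin{proof}
Given $f\in X_\gamma$, let $F:=2W\odot f$ and $\mathcal R_0f:=f+K*F'$. By \eqref{algebra} and Lemmas~\ref{lem:potential}(i) and \ref{lem:model}, $\mathcal R_0$ is uniformly bounded on $X_\gamma$. We have
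\[
\mathcal A\mathcal R_0f=f+K*D,\qquad D:=F'-F-2W\odot(K*F'),
\]
and $\nm{D}{Y_\gamma}\lesssim\nm{f}{X_\gamma}$. Theorem~\ref{thm:average}, applied to $F'$, and Lemma~\ref{lem:model} give $|\tau_k(D)|\lesssim\lambda_k^{-\gamma-1/2}\nm{f}{X_\gamma}$. By Lemma~\ref{lem:potential}(ii) and \eqref{algebra},
\[
\nm{K*D}{X_\gamma}\lesssim\lambda^{-1/2}\nm{f}{X_\gamma}.
\]
So for large $\lambda$ we can take $\mathcal R:=\mathcal R_0(\mathcal A\mathcal R_0)^{-1}$.
\end{proof}

\section{Singular stationary solutions}\label{sec:steady}

We can now prove the principal result of the paper.

\begin{theorem}\label{thm:steady}
Let $n\ge3$. For every sufficiently large $\lambda$ there is a solution $V\in L_2$ of \eqref{steady}, and hence of the unforced stationary Navier-Stokes equations in $\Rn$, with the following properties.
\begin{enumerate}
\item[(i)] For $x\in\Sigma$ and $0<r\le1$,
\[
\frac1{r^{n-2}}\int_{B(x,r)}|V|^2\approx\frac1{\lambda+\log(1/r)},
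\]
and $V\notin L_m(B(x,r))$ for any $m>2$.
\item[(ii)] $V$ is smooth in $\Rn\setminus\Sigma$, and for every multi-index $\alpha$,
\[
|D^\alpha V(x)|\le c_\alpha\,\frac{\min\{d(x)^{-1},d(x)^{1-n}\}}{d(x)^{|\alpha|}\,\big(\lambda+\log_+(1/d(x))\big)}.
\]
\item[(iii)] $2^ja_j(V)\lesssim(\lambda+j)^{-1}$ for $j\ge0$. In particular $V\in\mathring M_{2,n}$, and
\[
\nm{V}{L_2\cap M_{2,n}}\lesssim\lambda^{-1/2},\qquad\nm{V}{\cZ^1_q}\lesssim\lambda^{1/q-1}\quad(1<q\le\infty).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
\underline{Step 1}: We construct $V$. Apply Theorem~\ref{thm:average} to $F_0\in Y_1$. Since $\tau_{j+1}(F_0)=\sigma_*/\lambda_{j+1}$ and $\Gamma(\sigma_*,\sigma_*)=\sigma_*$,
\begin{equation}\label{WW}
\tau_k(W\otimes W)=\sum_{j\ge k}\frac{\sigma_*}{\lambda_j\lambda_{j+1}}+O(\lambda_k^{-3/2})=\frac{\sigma_*}{\lambda_k}+O(\lambda_k^{-3/2}).
\end{equation}
Thus $W\otimes W-F_0$ is bounded in $Y_1$ and has mean stresses $O(\lambda_k^{-3/2})$. By Lemma~\ref{lem:potential}(ii), the residual $e:=K*(W\otimes W)-W$ is bounded in $X_{3/2}$. Hence $\nm{e}{X_\gamma}\lesssim\lambda^{\gamma-3/2}$.

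The field $V=W+w$ solves \eqref{steady} if and only if $\mathcal Aw=e+K*(w\otimes w)$. By Corollary~\ref{cor:inverse} it is enough to solve
\[
w=\mathcal R\big(e+K*(w\otimes w)\big).
\]
From \eqref{algebra} and Lemma~\ref{lem:potential}(i),
\[
\nm{K*(w\odot w')}{X_\gamma}\lesssim\lambda^{1-\gamma}\nm{w}{X_\gamma}\,\nm{w'}{X_\gamma}.
\]
For large $\lambda$ the contraction principle gives a solution with $\nm{w}{X_\gamma}\lesssim\lambda^{\gamma-3/2}$. Then $\nm{w}{X_1}\lesssim\lambda^{-1/2}$ and $\nm{V}{X_1}\lesssim1$. In particular $V\in L_2$.

\underline{Step 2}: We prove (i). By Step 1, $\nm{V\otimes V-W\otimes W}{Y_1}\lesssim\lambda^{-1/2}$. Together with \eqref{Fbounds} and \eqref{WW}, this gives
\[
\tau_k(V\otimes V)=\lambda_k^{-1}\big(\sigma_*+O(\lambda^{-1/2})\big).
\]
Since $\sigma_*\ne0$, for large $\lambda$ we have $\int_{R^*}|V|^2\gtrsim\ell_k^{n-2}/\lambda_k$ for all $R\in\cD_k$ and all $k$. The ball $B(x,r)$ contains such a cube $R^*$ with $\ell_k\approx r$, which proves the lower bound. It meets only sets $A_j$ with $\ell_j\lesssim r$, so the upper bound follows from \eqref{Fbounds} and \eqref{tail}.

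For $m>2$, H\"older's inequality gives $\int_{R^*}|V|^m\gtrsim\mu(R)\,\ell_k^{2-m}\lambda_k^{-m/2}$. Sum over the cubes $R\in\cD_k$ contained in a fixed cube of the construction, and let $k\to\infty$.

\underline{Step 3}: We prove (ii) by the usual interior bootstrap. Fix $x\notin\Sigma$, and put $r:=d(x)/2$ and $b:=\omega(x)/\Lambda(x)$, so that $rb\le1$. On $B(x,r)$ we have $|V|+I(|V|^2)\lesssim b$, by Lemma~\ref{lem:potential}(i). Let $\eta$ be a smooth cut-off function at scale $r$, supported in this ball and equal to $1$ on a smaller concentric one. On a still smaller ball, the derivatives of order $|\alpha|$ of $K*((1-\eta)V\otimes V)$ are $O(r^{-|\alpha|}b)$. The term $K*(\eta V\otimes V)$ is one unit smoother than $\eta V\otimes V$ in the H\"older-Zygmund scale. After rescaling to the unit ball it carries the factor $rb^2\le b$. Iterating on finitely many shrinking balls, we get $|D^\alpha V(x)|\lesssim r^{-|\alpha|}b$.

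\underline{Step 4}: We prove (iii). Take a smooth $\zeta$, supported in the interior of $Q_0^*$ and equal to $1$ on $R^*$ for all $R\in\cD_1$. Put $\zeta_k(x):=\sum_{Q\in\cD_k}\zeta((x-c_Q)/\ell_k)$. Then $V=\sum_{k\ge0}V^k$, where $V^0:=(1-\zeta_0)V$ and $V^k:=(\zeta_{k-1}-\zeta_k)V$. By (ii),
\[
|D^\alpha V^0|\lesssim\lambda^{-1}(1+|x|)^{1-n-|\alpha|},\qquad|D^\alpha V^k|\lesssim\lambda_k^{-1}\ell_k^{1-|\alpha|}(\phi_{k-1}+\phi_k)\quad(k\ge1).
\]
Hence $\nm{V^0}{M_{1,n/2}\cap L_2}+\nm{\Delta V^0}{E}\lesssim\lambda^{-1}$, and $\nm{D^\alpha V^k}{E}\lesssim\lambda_k^{-1}\ell_k^{1-|\alpha|}$ for $k\ge1$. We have $a_j(f)\lesssim\nm{f}{E}$ for $j\ge0$, and $a_j(f)\lesssim4^{-j}\nm{\Delta f}{E}$ for $j\ge1$. Therefore
\[
2^ja_j(V^k)\lesssim\lambda_k^{-1}\min\{2^j\ell_k,(2^j\ell_k)^{-1}\},\qquad j,k\ge0.
\]
Summation over $k$ gives $2^ja_j(V)\lesssim(\lambda+j)^{-1}$. The other assertions follow from this and Lemma~\ref{lem:product}(i).
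\end{proof}

\begin{remark}
For suitable weak solutions in dimension three, smallness of the scaled energy $r^{-1}\sup_t\int_{B(x,r)}|v|^2$ at all small scales implies regularity, see \cite{GKT07}. Theorem~\ref{thm:steady} shows that this criterion is false for general weak solutions. It fails even for a stationary solution which is smooth outside a compact set of finite length, and whose scaled energy tends to zero uniformly in $x$.
\end{remark}

\section{Non-uniqueness}\label{sec:nonunique}

To reach a prescribed datum we add to $V$ a perturbation which is less singular than $V$ for $t>0$. This device is used for other singular solutions in \cite{CH26,Fuj26}.

\begin{theorem}\label{thm:nonunique}
Let $n\ge3$ and let $v_0\in\mathcal S$ be divergence free. For some $T>0$ there are infinitely many mild solutions with datum $v_0$ which belong to $C([0,T],\cZ^1_q)$ for all $q>1$. If $v_0=0$, then $T$ is arbitrary and, for given $q>1$, their norms can be made arbitrarily small.
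\end{theorem}

\begin{proof}
Let $\delta:=\frac14$ and $T\le1$. Let $\cW_T$ be the Banach space of all $y\in C((0,T],\cZ^1_1)$ with
\[
\nm{y}{\cW_T}:=\sup_{0<t\le T}t^{\delta/2}\,\nm{y(t)}{\cZ^{1+\delta}_\infty}<\infty.
\]
Let $V$ be any translate of a solution from Theorem~\ref{thm:steady}. We look for $v=V+y$, where
\begin{equation}\label{perturbed}
y=g-S(2V\odot y+y\otimes y),\qquad g(t):=e^{t\Delta}(v_0-V).
\end{equation}

\underline{Step 1}: Suppose that $\nm{\Delta_jF(s)}{E}\le(2^j\sqrt s)^{-b}$ for all $j$ and $s$, where $b=\delta$ or $b=2\delta$. By \eqref{heat},
\[
a_j(SF(t))\lesssim2^{-jb}\int_0^t\frac{(t-s)^{-b/2}}{\sqrt s\,(1+4^js)}\,ds\lesssim(2^j\sqrt t)^{-b}\min\{2^{-j},\sqrt t\}.
\]
Hence $2^ja_j(SF(t))\lesssim\min\{(2^j\sqrt t)^\delta,(2^j\sqrt t)^{-\delta}\}$. Each block of $SF$ is continuous for $t>0$, because $s\mapsto K_s$ is continuous in $L_1$. It follows that $SF\in\cW_T$ and that $SF$ is bounded in $\cZ^1_1$.

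By Lemma~\ref{lem:product}(ii), this applies to $V\odot y$ with $b=\delta$, and to $y'\odot y$ with $b=2\delta$. Since $\nm{V}{\cZ^1_\infty}\lesssim\lambda^{-1}$, the field $f:=S((2V+y')\odot y)$ satisfies
\begin{equation}\label{bilinear}
\nm{f}{\cW_T}+\sup_{t\le T}\nm{f(t)}{\cZ^1_1}\lesssim\big(\lambda^{-1}+\nm{y'}{\cW_T}\big)\nm{y}{\cW_T}.
\end{equation}

\underline{Step 2}: By \eqref{heat} and Theorem~\ref{thm:steady}(iii), $g\in C([0,T],\cZ^1_q)$ for all $q>1$, and
\[
\nm{g}{\cW_T}\lesssim\lambda^{-1}+T^{\delta/2}\nm{v_0}{\cZ^{1+\delta}_\infty}.
\]
Also $\nm{g}{\cW_t}\to0$ as $t\to0$, because $2^ja_j(v_0-V)\to0$. Take $\lambda$ large and $T$ small, with $T=1$ if $v_0=0$. By \eqref{bilinear} and the contraction principle, \eqref{perturbed} has a solution with $\nm{y}{\cW_t}\le2\nm{g}{\cW_t}$ for $0<t\le T$.

Applying \eqref{bilinear} on $(0,t]$, we see that $y-g$ tends to zero in $\cZ^1_1$ as $t\to0$. Thus $v=V+y\in C([0,T],\cZ^1_q)$ for all $q>1$. Adding \eqref{perturbed} to $V=e^{t\Delta}V-S(V\otimes V)$ shows that $v$ is a mild solution with datum $v_0$. If $v_0=0$, its norm is $O(\lambda^{1/q-1})$. In that case a time $T>1$ is reached by letting the solution vanish on $[0,T-1]$.

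\underline{Step 3}: For $t>0$, interpolation between $L_1$ and $L_\infty$ gives $\nm{\Delta_jy(t)}{L_m}\lesssim t^{-\delta/2}2^{j(1-2/m-\delta)}$ for $j\ge1$. So $y(t)\in L_m$ for some $m>2$. By Theorem~\ref{thm:steady}, the points near which $v(t)$ is not in $L_m$ form exactly the chosen translate of $\Sigma$. Different translates therefore give different solutions.
\end{proof}

\section{Uniqueness and the classification}\label{sec:unique}

It remains to prove uniqueness in the complementary range. For $q\le1$ we obtain a time-dependent counterpart of the theorem of Cheskidov and Hou quoted in the Introduction. For $2u<np$ we first gain some integrability. We then use the principle that integrability above $2$ and continuity in $B^{-1}_{\infty,\infty}$ lead to uniqueness, which appears in work of Lemari\'e-Rieusset \cite{LR07b} and May \cite{May10}. We put it in the form of a pointwise estimate in the manner of Hedberg \cite{Hed72}.

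For a function $D$ on $(0,T)\times\Rn$, $T\le1$, let
\[
\cM D(t,x):=\sup_{0<r\le\sqrt t}\ \frac1r\int_0^{r^2}\!\!\int_{\Rn}\frac{|D(t-s,x-y)|}{(\sqrt s+|y|)^{n+1}}\,dy\,ds,
\]
and $[D]_{\rho,T}:=\sup_x\nm{D}{L_\rho((0,T)\times B(x,1))}$. The next lemma is proved in the Appendix.

\begin{lemma}\label{lem:maximal}
If $1<\rho<\infty$, then $[\cM D]_{\rho,T}\lesssim[D]_{\rho,T}$ uniformly in $T\le1$.
\end{lemma}

\begin{theorem}\label{thm:unique}
Let $1\le p\le u\le\infty$ and $0<q\le\infty$, and assume that $q\le1$ or $2u<np$. Then two mild solutions in $C([0,T],\cN_{p,u,q})$ with the same datum coincide.
\end{theorem}

\begin{proof}
By \eqref{embed} we may assume that one of the following holds:
\begin{enumerate}
\item[(a)] the space is $B^{-1}_{\infty,1}$;
\item[(b)] $q=\infty$, $p>2$, $n<u<\infty$ and $2u<np$.
\end{enumerate}

\underline{Step 1}: We have $\nm{e^{t\Delta}f}{\cK_1}\lesssim\nm{f}{\cN_{p,u,q}}$. In case (a) this follows from $\nm{e^{t\Delta}\Delta_jf}{\cK_1}\lesssim2^{-j}\|\Delta_jf\|_\infty$. In case (b) it follows from H\"older's inequality and the bound
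\[
\sqrt t\,\|e^{t\Delta}f\|_\infty+t^{(1-n/u)/2}\nm{e^{t\Delta}f}{M_{p,u}}\lesssim\nm{f}{\cN_{p,u,q}},\qquad t\le1,
\]
which is a consequence of \eqref{heat}. Bounded functions are dense, so Lemma~\ref{lem:regular} applies to every divergence free $v_0\in L_{2,\uloc}\cap\cN_{p,u,q}$.

Let $z$ be the solution given by that lemma, and let $v$ be a mild solution in our class with the same datum. It suffices to prove that $v=z$ near $t=0$. Indeed, two solutions can be restarted at the last time up to which they agree. We may thus take $T\le1$ as small as we wish. Put
\[
w:=v-z,\qquad D:=v\otimes v-z\otimes z=w\otimes w+2w\odot z,
\]
so that $w=-SD$. The range of $v$ is compact in $\cN_{p,u,q}$, and therefore
\[
\varepsilon:=\sup_{t\le T}\sqrt t\,\|z(t)\|_\infty+\sup_{t\le T,\ r^2\le T}r\,\|e^{r^2\Delta}v(t)\|_\infty\longrightarrow0\qquad\text{as }T\to0.
\]

\underline{Step 2}: We treat case (a). Let $b:=\sup_{t\le T}[D(t)]_1<\infty$. Then $[w(t)]_1\lesssim\sqrt t\,b$ and, by \eqref{heat}, $[\Delta_jw(t)]_1\lesssim2^{-j}b$. In particular $[w\odot z]_1\lesssim\varepsilon b$. For given $t$ choose $J\ge0$ with $2^{-J}\approx\sqrt t$. The identity
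\[
w\otimes w=P_Jw\otimes P_Jw+\sum_{j>J}\Delta_jw\odot(P_jw+P_{j-1}w)
\]
holds locally in $L_1$, and gives
\[
[w\otimes w(t)]_1\lesssim b\sum_{j\ge J}2^{-j}\|P_jw(t)\|_\infty\lesssim b\Big(\varepsilon+\sum_{i\ge0}\min\{1,2^{i-J}\}\,2^{-i}\|\Delta_iv(t)\|_\infty\Big).
\]
The last sum tends to zero as $J\to\infty$, uniformly on compact subsets of $B^{-1}_{\infty,1}$. For small $T$ we get $b\le b/2$. Hence $D=0$ and $w=0$.

\underline{Step 3}: In case (b) we show first that $[D]_{\rho,T}<\infty$ for some $\rho>1$. Let $f:=S(v\otimes v)=e^{t\Delta}v_0-v$. The first expression gives $[\Delta_jf(t)]_1\lesssim2^{-j}$, and the second gives $[\Delta_jf(t)]_p\lesssim2^{-j(n/u-1)}$, with constants depending on $v$. Let $2<m<\min\{p,4\}$ and write $\frac1m=1-\vartheta+\frac\vartheta p$, so that $\vartheta>\frac12$. By H\"older's inequality,
\[
[\Delta_jf(t)]_m\lesssim2^{-j\beta},\qquad\beta=\frac2m-1+\vartheta\Big(\frac nu-\frac2p\Big).
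\]
Since $2u<np$, we can fix $m$ so close to $2$ that $\beta>0$. Then $f$ is bounded in $L_{m,\uloc}$.

The fields $e^{t\Delta}v_0$ and $z$ are bounded in $L_{2,\uloc}$ and are $O(t^{-1/2})$ in $L_\infty$. The $m$-th powers of their norms in $L_{m,\uloc}$ are therefore $O(t^{1-m/2})$, which is integrable. So $\rho:=m/2$ is admissible.

\underline{Step 4}: We complete case (b). From $w=-SD$ we have $|w|\lesssim\sqrt t\,\cM D$, and hence $|w|\,|z|\lesssim\varepsilon\cM D$. For $r^2\le t/2$ we also have
\[
w(t)=e^{r^2\Delta}w(t-r^2)-\int_0^{r^2}K_s*D(t-s)\,ds,\qquad\text{so}\qquad|w|\lesssim\frac\varepsilon r+r\,\cM D.
\]
Where $\cM D\ge2\varepsilon/t$ we take $r^2=\varepsilon/\cM D$. Elsewhere we use $|w|\lesssim\sqrt t\,\cM D$. In both cases $|w|^2\lesssim\varepsilon\cM D$. Thus $|D|\lesssim\varepsilon\cM D$ almost everywhere. For small $T$, Lemma~\ref{lem:maximal} and Step 3 force $D=0$, and then $w=0$.
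\end{proof}

We now combine the two halves. Recall that $\cN_{p,u,q}=\cN^{n/u-1}_{p,u,q}$ when $q<\infty$.

\begin{theorem}\label{thm:main}
Let $n\ge3$ and $T>0$.
\begin{enumerate}
\item[(i)] Let $1\le p\le u\le\infty$ and $0<q\le\infty$. Mild solutions are unique in $C([0,T],L_2\cap\cN_{p,u,q})$ if and only if $q\le1$ or $2u<np$.
\item[(ii)] Let $2\le p\le n$. Mild solutions are unique in $C([0,T],L_2\cap\mathring M_{p,n})$ if and only if $p>2$.
\end{enumerate}
In each case of non-uniqueness, the zero datum has infinitely many solutions of arbitrarily small norm. All assertions remain true with $L_{2,\uloc}$ in place of $L_2$.
\end{theorem}

\begin{proof}
The uniqueness statements follow from Theorem~\ref{thm:unique}; for (ii), where they are known, note that $\mathring M_{p,n}\hookrightarrow\cN_{p,n,\infty}$. Suppose that $q>1$ and $np\le2u$, and put $q_0:=\min\{q,2\}$. By \eqref{embed} and Lemma~\ref{lem:product}(i),
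\[
\cZ^1_{q_0}\hookrightarrow L_2\cap\mathring M_{2,n}\cap\cN_{p,u,q}.
\]
Theorem~\ref{thm:nonunique} now gives the remaining statements.
\end{proof}

\begin{remark}
The case $u=\infty$ says that finite energy solutions are unique in $B^{-1}_{\infty,q}$ exactly when $q\le1$. The case $p=u<\infty$, $q<\infty$, shows that non-uniqueness in the critical Besov spaces, as found in \cite{Fuj26}, cannot occur among solutions bounded in $L_{2,\uloc}$. The solutions of Theorem~\ref{thm:nonunique} have infinite Dirichlet integral, so they say nothing about uniqueness in the Leray-Hopf class.
\end{remark}

\begin{remark}
The logarithmic rate in Theorem~\ref{thm:steady} is optimal among powers of the logarithm. In the notation of \cite{AC}, part (iii) says that $V\in\cN^{\boldsymbol w}_{1,n/2,\infty}$ for the admissible weights $w_j=2^j(1+j)$. For $w_j=2^j(1+j)^b$ with $b>1$, that space embeds into $\cN^1_{1,n/2,1}$. By the proof of Theorem~\ref{thm:unique}, a square integrable stationary solution in it agrees for small times with the solution of Lemma~\ref{lem:regular}, and is therefore bounded.
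\end{remark}

\section*{Appendix}

\subsection*{Proof of Lemma~\ref{lem:regular}}

Let $z^0:=e^{t\Delta}v_0$ and $z^{m+1}:=z^0-S(z^m\otimes z^m)$. If $T$ is small, the bilinear estimate of Koch and Tataru shows that $z^m$ converges in $\cK_T$ to some $z$, and that $\nm{z^m}{\cK_t}\le2\nm{z^0}{\cK_t}$ for all $t\le T$. Moreover,
\[
[z^{m+1}(t)]_2\le[v_0]_2+c\,\nm{z^m}{\cK_T}\int_0^t\frac{[z^m(s)]_2}{\sqrt{s(t-s)}}\,ds .
\]
For small $T$, induction gives $[z^m(t)]_2\le2[v_0]_2$. This bound passes to $z$ by Fatou's lemma.

\subsection*{Proof of Lemma~\ref{lem:model}}

Let $\nm{F}{Y_\gamma}\le1$, and let $g_k$ be the function on $\Sigma$ which equals $\mu(Q)^{-1}\int_{A_Q}F$ on $Q\in\cD_k$. Then $|g_k|\lesssim\lambda_k^{-1-\gamma}$ and $\tau_k(F)=\sum_{j\ge k}\E_kg_j$. We first find functions $\eta_k$, constant on the cubes of $\cD_k$, such that
\[
\eta_k=(\Id+\lambda_k^{-1}\sL)\,\E_k\eta_{k+1}+g_k,\qquad|\eta_k|\lesssim\lambda_k^{-\gamma}.\tag{A.1}
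\]

We use the Lyapunov-Perron splitting. Write $\Sym=\Sym^-\oplus\Sym^+$, where the summands are the $\sL$-invariant subspaces belonging to the eigenvalues with real part less than $\gamma$ and greater than $\gamma$, respectively. Let $g_j^\pm$ be the components of $g_j$. For $k\le j$ put
\[
\Pi_{k,j}:=\prod_{i=k}^{j-1}(\Id+\lambda_i^{-1}\sL)=\exp\big(\sL\log(\lambda_j/\lambda_k)+O(\lambda^{-1})\big).
\]
The second expression is valid for large $\lambda$, and its error term commutes with $\sL$. Hence, for some $\varepsilon>0$,
\[
\|\Pi_{k,j}|_{\Sym^-}\|\lesssim(\lambda_j/\lambda_k)^{\gamma-\varepsilon},\qquad\|\Pi_{k,j}^{-1}|_{\Sym^+}\|\lesssim(\lambda_k/\lambda_j)^{\gamma+\varepsilon}.
\]
Define
\[
\eta_k:=\sum_{j\ge k}\Pi_{k,j}\,\E_kg_j^--\sum_{0\le j<k}\Pi_{j,k}^{-1}\,g_j^+ .
\]
The recursion in (A.1) follows by substitution, since $\E_kg_j=g_j$ for $j\le k$. The bound holds because
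\[
|\eta_k|\lesssim\lambda_k^{-\gamma+\varepsilon}\sum_{j\ge k}\lambda_j^{-1-\varepsilon}+\lambda_k^{-\gamma-\varepsilon}\sum_{j<k}\lambda_j^{-1+\varepsilon}\lesssim\lambda_k^{-\gamma}.
\]

Now put
\[
g_k':=\eta_k-\E_k\eta_{k+1}=g_k+\lambda_k^{-1}\sL\,\E_k\eta_{k+1},
\]
so that $|g_k'|\lesssim\lambda_k^{-1-\gamma}$. On $A_Q$, $Q\in\cD_k$, let $F'$ be $\phi_k$ times the value of $g_k'$ on $Q$. Let $F':=0$ on $A_{-1}$. Then $F'$ depends linearly on $F$, $\nm{F'}{Y_\gamma}\lesssim1$, and $\tau_k(F')=\sum_{j\ge k}\E_kg_j'$. With the first expression for $g_j'$, this sum telescopes to $\eta_k$. With the second, it gives the identity in the lemma.

\subsection*{Proof of Lemma~\ref{lem:maximal}}

Extend $D$ by zero in time and fix $x_0\in\Rn$. Let $M_x$ and $M_t$ be the Hardy-Littlewood maximal operators in space and in time. Put $D_1:=D\chi_{B(x_0,2)}$ and $D_2:=D-D_1$. The inner integral in $\cM D_1$ is $\lesssim s^{-1/2}M_xD_1(t-s,x)$, so $\cM D_1\lesssim M_tM_xD_1$. On $B(x_0,1)$ we have $\cM D_2\lesssim M_tg$, where
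\[
g(t):=\int_{\Rn}\frac{|D(t,y)|}{(1+|y-x_0|)^{n+1}}\,dy.
\]
Minkowski's inequality gives $\nm{g}{L_\rho(0,T)}\lesssim[D]_{\rho,T}$. The lemma now follows from the maximal theorem in each variable.

\end{document}
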